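\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate,tikz-cd}

\newtheorem{thmannounce}{Theorem}
\renewcommand{\thethmannounce}{\Alph{thmannounce}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Nis}{\mathrm{Nis}}
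\newcommand{\et}{\text{\'et}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\uMap}{\underline{\operatorname{Map}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\ra}{\rightarrow}

\title{Homotopy type of iterated loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebraic double loop group of a simply connected simple complex group $G$ is weakly equivalent to the group of continuous maps from the $2$-torus to $G$. More generally, the stack of $G$-bundles on any smooth affine surface has the homotopy type of the space of topological bundles, while for the gauge group the defect is measured by zero-cycles. In three or more variables the equivalence fails. We determine the rational homotopy type for any number $n$ of variables, and the integral one for $n=3$ and for $\SL_r$ with $r\geq n-1$. As an application we classify the higher central extensions of double loop groups over smooth test schemes.
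\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G$ be a simply connected simple algebraic group over $\C$. By a theorem of Quillen and of Garland--Raghunathan (see \cite{GR}, \cite{Mit}), restriction to the unit circle is a homotopy equivalence
\[
G(\C[t^{\pm1}]) \overset{\simeq}{\ra} \Map(S^1,G).
\]
Accordingly, central extensions of the loop group by $\Gm$ are classified by a topological invariant, the level.

In \cite{FZ} and \cite{OZ} double loop groups are given central extensions by $\B\Gm$. Heleodoro's determinant map \cite{Hel} addresses all $n$: it attaches to a representation of $G$ a graded extension by $\B^{n-1}\Gm$ of the functor
\[
L^nG(R) = G\big(R((t_1))\cdots((t_n))\big).
\]
These constructions leave two questions open:
\begin{enumerate}[1)]
\item is $L^nG$ an algebraic model for $\Map(\T^n,G)$, where $\T^n=(S^1)^n$, and if not, what is its homotopy type?
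\item which central extensions does $L^nG$ have, apart from the determinant?
\end{enumerate}

A functor $\sY$ on complex varieties has a homotopy type $|\sY|$, its Betti realization. For an affine variety $X$, let $G[X]$ be the ind-group of regular maps $X\ra G$. Then $|G[X]|$ is the group $G(\C[X])$ with its usual inductive limit topology. We show that $|G[\Gm^n]|\simeq|L^nG|$ (Proposition \ref{prop:formal}), so restriction to $\T^n$ defines a map
\[
\rho_n: |L^nG| \ra \Map(\T^n,G).
\]
Our main result extends the theorem of Quillen and Garland--Raghunathan to two variables.

\begin{thmannounce}[Theorem \ref{thm:double}]
\label{A}
The map $\rho_2$ is an equivalence. That is,
\[
G(\C[x^{\pm1},y^{\pm1}]) \ra \Map(\T^2,G)
\]
is a weak homotopy equivalence.
\end{thmannounce}

The same method handles every affine surface. Write $\sC_X$ for the Nisnevich sheaf associated with $U\mapsto\CH^2(U\times X)$. Its value on a field $k$ is $\CH_0(X_k)$.

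\begin{thmannounce}[Theorems \ref{thm:bun}, \ref{thm:gauge} and Corollary \ref{cor:pg}]
\label{B}
Let $X$ be a smooth connected affine surface.
\begin{enumerate}[(1)]
\item The stack of $G$-bundles on $X$ satisfies $|\Bun_G(X)|\simeq\Map(X,\B G)$.
\item There is a fiber sequence $|G[X]|\ra\Map(X,G)\ra\Omega|\sC_X|$.
\item The map $|G[X]|\ra\Map(X,G)$ is an equivalence if $\CH_0(X)=0$. It is not one if a smooth compactification of $X$ has $p_g>0$.
\end{enumerate}
\end{thmannounce}

Part (1) gives the Atiyah--Bott formula for affine surfaces: $H^*(\Bun_G(X),\Q)$ is free on the K\"unneth components of the characteristic classes. Bloch's conjecture implies that the two cases in (3) are exhaustive. It is known for surfaces not of general type \cite{BKL}, and the recent preprint \cite{OAI} announces it in general. Granting it, $G[X]$ models $\Map(X,G)$ if and only if $p_g=0$. None of our proofs depends on this.

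Theorem \ref{A} is sharp. Let $P_1,\dots,P_\ell$ be homogeneous generators of $H^*(\B G,\Q)$, with $P_i$ of degree $2d_i$ and $d_1=2$. For $J\subset\{1,\dots,n\}$, let $P_{i,J}=P_i/[\T^J]$ be the transgression of $P_i$ along the coordinate subtorus $\T^J$. It has degree $2d_i-|J|$, and we give it \emph{weight} $d_i-|J|$.

\begin{thmannounce}[Theorems \ref{thm:SL}, \ref{thm:three} and \ref{thm:rational}]
\label{C}
\leavevmode
\begin{enumerate}[(1)]
\item The map $\rho_3$ is an equivalence onto the identity component.
\item For $r\geq\max(2,n-1)$ one has
\[
|L^n\SL_r| \simeq \prod_{J\subset\{1,\dots,n\}} \tau_{\geq |J|-2}\,\Omega^{|J|}\SU(r),
\]
and $\rho_n$ is the product of the covering maps.
\item For all $G$ and $n$, the ring $H^*(|\B L^nG|,\Q)$ is free graded commutative on the $P_{i,J}$ of non-negative weight. Those of negative weight vanish.
\end{enumerate}
\end{thmannounce}

All three theorems come from one result in motivic homotopy theory.

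\begin{thmannounce}[Theorem \ref{thm:comparison}]
\label{D}
Let $q\geq2$, and let $\sY$ be a simply connected motivic space over $\C$ whose $S^1$-suspension spectrum is $q$-effective. If $X$ is a smooth surface, or a torus of dimension at most $q$, then
\[
|\uMap(X,\sY)| \simeq \Map(X,|\sY|).
\]
\end{thmannounce}

The number two in Theorem \ref{A} appears because $\B G$ is $2$-effective, but not $3$-effective.

For the second question we restrict $L^nG$ to smooth test schemes. Let $\mathrm{Ext}_n(G)$ be the group of its central extensions by $\B^{n-1}\Gm$ there.

\begin{thmannounce}[Theorem \ref{thm:extensions}]
\label{E}
The topological class $\mathrm{Ext}_n(G)\ra H^{n+2}(|\B L^nG|,\Z)$ has divisible kernel, and its image consists of the classes that rationally have weight one. For $n=2$ it is injective. Thus central extensions of $L^2G$ by $\B\Gm$ correspond bijectively to the classes in $H^4(\B\Map(\T^2,G),\Z)$ that are rationally transgressed from invariant cubic forms.
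\end{thmannounce}

In particular $\mathrm{Ext}_2(G)$ has rank one for $G=\SL_r$ with $r\geq3$, where the determinant spans it rationally (Remark \ref{rem:det}), and is finite for all other $G$. We make no claim about extensions that are only visible on singular or non-reduced schemes. We also leave open the integral homotopy type for $n\geq4$ outside the range of Theorem \ref{C}(2).

The closest earlier results are as follows. Affine curves were treated by Teleman \cite{Tel}, and Bachmann \cite{Bac19} identified the affine Grassmannian with $\Omega_{\Gm}G$. For the stable group $\mathrm{GL}_\infty$ our questions belong to semi-topological K-theory, see \cite{FHW}. The rational splitting of $\SL_r$ is due to Asok--Fasel--Hopkins \cite{AFH}. Our stable arguments adapt Levine's use of the slice tower in \cite{Lev14}. The idea of resolving a space by effective spectra, with the help of Bachmann's theorem \cite{Bac21}, is taken from Asok--Bachmann--Hopkins \cite{ABH}. In \cite{ABH2} these authors announce comparisons between motivic and topological homotopy classes of maps out of even cellular varieties, based on the Wilson space hypothesis. We study a different object, the realization of the whole mapping sheaf. Our sources need not be cellular, and we do not use that hypothesis.

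Section 1 collects the properties of Betti realization and proves the stable form of Theorem \ref{D}. Section 2 proves the unstable form. Section 3 treats surfaces, and Section 4 treats loop groups and their extensions.

\subsection*{Conventions}
\begin{itemize}
\item We work with $\infty$-categories. A sheaf is a Nisnevich sheaf on the category $\Sm$ of smooth complex varieties. A functor on smooth affine varieties is identified with its associated sheaf, and sheaves are evaluated on fields by passing to colimits.
\item An object is \emph{$c$-connective} if its homotopy sheaves vanish in degrees $<c$. A map is $c$-connective if its fibers are.
\item $\uMap$ is the internal mapping object of sheaves. $\Map$ is the topological mapping space, in which $X$ and $G$ stand for their complex points.
\item $\Sigma^\infty\dashv\Omega^\infty$ relates pointed motivic spaces to the category $\SHS$ of motivic $S^1$-spectra, and $\sigma^\infty\dashv\omega^\infty$ relates $\SHS$ to the category $\SH$ of $\mathbb{P}^1$-spectra. The motive of $E\in\SHS$ is $M(E)=H\Z\wedge\sigma^\infty E$.
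\end{itemize}

\section{Preliminaries on Betti realization}

Here we isolate the limits that commute with realization, recall the results on effective spectra that we need, and apply them to mapping spectra.

\subsection{Set up and definitions}

Let $|-|$ be the colimit-preserving functor from presheaves of spaces on $\Sm$ to spaces with $|U|=U(\C)$. It preserves finite products and inverts motivic equivalences (\cite{MV}, \cite{DI}). It preserves $c$-connective maps of sheaves, since these are generated under colimits by the projections $S^c\times U\ra U$. It extends to colimit-preserving symmetric monoidal functors on $\SHS$ and $\SH$. For connective $E\in\SHS$ one has $|\Omega^\infty E|\simeq\Omega^\infty|E|$, because realization preserves grouplike commutative monoids and their deloopings.

We use two results of Blanc \cite[\S3.5]{Bla} about presheaves on all schemes of finite type: realization inverts proper hypercoverings, and it is unchanged by restriction to $\Sm$. In particular, the realization of an ind-scheme of ind-finite type is the colimit of its spaces of complex points.

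For $X\in\Sm$, evaluation gives a natural \emph{comparison map}
\[
|\uMap(X,\sY)| \ra \Map(X,|\sY|),
\]
and similarly for spectra. The next notion is Rezk's \cite{Rez}.

\begin{defn}
A map of sheaves is a \emph{realization fibration} if $|-|$ preserves every pullback square obtained from it by base change.
\end{defn}

Realization fibrations are closed under composition.

\begin{lem}
\label{lem:principal}
Let $\sP'$ be the fiber of a map $\sP\ra\sB$ to a pointed connected sheaf. Then $|\sP'|$ is the fiber of $|\sP|\ra|\sB|$, and $\sP'\ra\sP$ is a realization fibration.
\end{lem}

\begin{proof}
For $H=\Omega\sB$ one has $\sB\simeq\B H$ and $\sP\simeq\sP'/H$. Hence $|\sB|\simeq\B|H|$ and $|\sP|\simeq|\sP'|/|H|$, which is the first claim. Applying it to every base change of $\sP'\ra\sP$ gives the second.
\end{proof}

\begin{lem}
\label{lem:alteration}
Let $\sY'\ra\sY$ be a monomorphism of presheaves. Suppose that every $U\ra\sY$ factors through $\sY'$ after composing with some proper surjection $U'\ra U$ in $\Sm$. Then $|\sY'|\simeq|\sY|$.
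\end{lem}

\begin{proof}
Colimits of presheaves are universal, so we may assume that $\sY=U$ and that $\sY'$ is a sieve containing $U'\ra U$. The sieve it generates among all schemes of finite type is a covering sieve for the proper topology, and so has realization $U(\C)$. Its restriction to $\Sm$ is $\sY'$.
\end{proof}

\subsection{Recollection on effective spectra}

We use the following results of Morel (\cite{Mor05}, \cite{Mor}). Motivic localization preserves connectivity. The homotopy sheaves of motivic $S^1$-spectra, and of simply connected motivic spaces, are strictly $\A^1$-invariant. Such a sheaf $A$ is unramified, so $A(U)\subset A(\C(U))$ for connected $U$. The functor $\Omega_{\Gm}$ preserves connected spaces. On the homotopy sheaves of spectra and of connected spaces, it acts by the exact contraction functor $A\mapsto A_{-1}$. We record two consequences.

\begin{lem}
\label{lem:elementary}
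\leavevmode
\begin{enumerate}[(1)]
\item If $E\in\SHS$ is $c$-connective, then $\uMap(X,E)$ is $(c-\dim X)$-connective. It is $c$-connective if $X$ is a torus.
\item If a strictly invariant sheaf $A$ vanishes on all algebraically closed fields, then $|A|\simeq\ast$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement of (1) can be checked on fields $k$, where it holds because $X_k$ has cohomological dimension at most $\dim X$. The second follows from $\uMap(\Gm,E)\simeq E\oplus\Omega_{\Gm}E$.

In (2), a section over a connected $U$ dies in a finite extension of $\C(U)$. Being unramified, it dies on a resolution of the normalization of $U$ in that extension. Now apply Lemma \ref{lem:alteration}.
\end{proof}

Let $\SHS(q)$ be the localizing subcategory generated by the objects $\Gm^{\wedge q}\wedge U_+$, and define $\SH(q)$ in the same way. Their objects are called \emph{$q$-effective}, or just effective if $q=0$. The category $\SHS(q)$ is a tensor ideal. Let $f_q$ be the $q$-effective cover and $\lambda_q$ the cofiber of $f_q\ra\mathrm{id}$. Both commute with colimits. The $q$-th slice is $s_q=\lambda_{q+1}f_q$. Each of $\SHS(q)$ and $\SH(q)$ has a t-structure whose connective part is generated under colimits and extensions by the objects $\Gm^{\wedge q}\wedge U_+$.

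\begin{thm}
\label{thm:inputs}
Let $q\geq0$.
\begin{enumerate}[(i)]
\item \textup{(\cite[\S6]{BY}, \cite[Proposition 4]{Bac17})} In both categories $f_q$ preserves connectivity, and a $q$-effective object is connective for the above t-structure if and only if it is connective in the usual sense. The functor $\Omega^q_{\Gm}:\SHS(q)\ra\SHS$ is t-exact.
\item \textup{(\cite{Lev08}, \cite{Pel})} The functor $\omega^\infty$ maps $\SH(q)$ into $\SHS(q)$. Slices in $\SH$ are $H\Z$-modules.
\item \textup{(\cite[\S4]{Bac21})} For $q\geq2$, the functor $\omega^\infty:\SH(q)^\heartsuit\ra\SHS(q)^\heartsuit$ is an equivalence.
\end{enumerate}
\end{thm}

The case $q=2$ of (iii) uses that the characteristic is zero. It gives the following form of the conservativity results of \cite{Bac21}.

\begin{lem}
\label{lem:conservative}
Let $E\in\SHS(2)$ be bounded below.
\begin{enumerate}[(1)]
\item If $M(E)\otimes\Q=0$, then $E\otimes\Q=0$.
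\item If $M(E)$ is $3$-effective, then so is $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $E'=E\otimes\Q$ in case (1) and $E'=\lambda_3E$ in case (2), and suppose $E'\neq0$. The lowest homotopy object of $E'$ in $\SHS(2)$ has the form $\omega^\infty F$, by Theorem \ref{thm:inputs}(iii).

In case (1), $F$ is rational, and hence an $H\Q$-module by Morel's theorem \cite[\S16.2]{CD}. In case (2), t-exactness gives $\Omega^3_{\Gm}\omega^\infty F=0$. So $f_3F=0$, and $F=s_2F$ is an $H\Z$-module.

In either case the nonzero map $E'\ra\Sigma^c\omega^\infty F$ remains nonzero on $E$. Its adjoint factors through $M(E)\ra\Sigma^cF$, which is zero by hypothesis. This is a contradiction.
\end{proof}

\subsection{Application: realization of mapping spectra}

\begin{prop}
\label{prop:counit}
For $F\in\SH$ effective and bounded below, the counit induces an equivalence $|\omega^\infty F|\ra|F|$.
\end{prop}

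\begin{proof}
The spectra $F$ for which this map is an equivalence form a localizing subcategory. We first show that it contains $H\Z\wedge U_+$ for $U$ affine.

By \cite{RO} and cancellation, $\omega^\infty(H\Z\wedge U_+)$ is the motivic localization of the sheaf of finite correspondences to $U$. This sheaf is the group completion of $\coprod_m\Sym^mU$ by \cite{SV}. By the Dold--Thom theorem its realization is the free $H\Z$-module on $U(\C)$. The same is true of $|H\Z\wedge U_+|$, since motivic $H\Z$ realizes to $H\Z$ \cite[\S5]{Lev14}. The counit is $H\Z$-linear and respects the maps from $\Sigma^\infty U(\C)_+$, so it is an equivalence.

By the bar resolution, the subcategory contains all effective $H\Z$-modules. It therefore contains $\lambda_qF$, which is a finite extension of slices.

Finally, let $F$ be $c$-connective. By Theorem \ref{thm:inputs}, both $f_qF$ and $\omega^\infty f_qF$ are built by colimits and extensions from objects $\Sigma^c\Gm^{\wedge q}\wedge U_+$. Their realizations are thus $(c+q)$-connective. So the cofiber of $|\omega^\infty F|\ra|F|$ is $(c+q)$-connective for every $q$.
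\end{proof}

\begin{prop}
\label{prop:stable}
Let $q\geq\max(2,\dim X)$, and let $E\in\SHS(q)$ be bounded below. Then $|\uMap(X,E)|\ra\Map(X,|E|)$ is an equivalence.
\end{prop}

\begin{proof}
The cofiber is an exact functor of $E$ that lowers connectivity by at most $2\dim X$. Using the Postnikov tower in $\SHS(q)$, we may assume that $E$ lies in the heart. Then $E=\omega^\infty F$ with $F\in\SH(q)$ connective.

By resolution of singularities and purity, $X_+$ lies in the thick subcategory of $\SH$ generated by Thom spectra $Z^N$, with $Z$ smooth and proper and $\dim Z+\operatorname{rank}N=\dim X$. By Atiyah duality, the dual $D$ of $X_+$ is compact and $(-\dim X)$-effective. So $D\wedge F$ is effective and bounded below. Proposition \ref{prop:counit} now identifies the comparison map with
\[
|\omega^\infty(D\wedge F)|\simeq|D\wedge F|\ra\Map(X,|F|).
\]
This is an equivalence because realization is symmetric monoidal.
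\end{proof}

\section{Comparison theorem for motivic spaces}

We now pass from spectra to spaces. To do so we build a tower of principal fibrations with effective layers, whose bases stay connected after applying $\uMap(X,-)$.

\subsection{Effective spaces}

\begin{defn}
A pointed motivic space $\sY$ is \emph{$q$-effective} if $\Sigma^\infty\sY$ is. A pointed map $f$ is an \emph{equivalence below weight $q$} if the cofiber of $\Sigma^\infty f$ is $q$-effective.
\end{defn}

Such maps satisfy two-out-of-three and are closed under colimits and finite products. The next lemma is a stable variant of the closure properties in \cite{ABH}.

\begin{lem}
\label{lem:closure}
Let $E\in\SHS(q)$ be $2$-connective. Then $\Omega^\infty E$ is $q$-effective. If $\sP'$ is the fiber of a pointed map $\sP\ra\Omega^\infty E$, then $\sP'\ra\sP$ is an equivalence below weight $q$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_q$. Let $H$ be a connected group in motivic spaces such that $\lambda\Sigma^\infty H$ is $c$-connective, with $c\geq1$. The cofiber of $\Sigma H\ra\B H$ has a filtration with quotients $(\Sigma H)^{\wedge m}$ for $m\geq2$. We have $\lambda(E_1\wedge E_2)\simeq\lambda(\lambda E_1\wedge\lambda E_2)$, and $\lambda$ preserves connectivity. So $\lambda\Sigma^\infty$ of this cofiber is $(2c+2)$-connective. As $2c+2\geq c+3$, it follows that $\lambda\Sigma^\infty\B H$ is $(c+1)$-connective and
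\[
\pi_c\,\lambda\Sigma^\infty H\cong\pi_{c+1}\,\lambda\Sigma^\infty\B H .
\]

Let $E'$ be $q$-effective and $1$-connective. Apply this to $H=\Omega^\infty\Sigma^mE'$ for $m=0,1,\dots$, and use $E'\simeq\colim_m\Sigma^{-m}\Sigma^\infty\Omega^\infty\Sigma^mE'$. A lowest nonzero homotopy sheaf of $\lambda\Sigma^\infty\Omega^\infty E'$ would then be a homotopy sheaf of $\lambda E'=0$. Hence $\Omega^\infty E'$ is $q$-effective.

This applies to $E'=E$ and to $E'=\Sigma^{-1}E$. For $H=\Omega^\infty\Sigma^{-1}E$ we have $\sP\simeq\sP'/H$. The cofiber of $\sP'\ra\sP$ is therefore filtered by the $q$-effective objects $\sP'_+\wedge(\Sigma H)^{\wedge m}$, $m\geq1$.
\end{proof}

\subsection{Main result}

\begin{thm}
\label{thm:comparison}
Let $X$ be a smooth variety of dimension at most two, or a torus. Let $f:\sY\ra\sP$ be a pointed $c$-connective map of simply connected motivic spaces, with $c\geq2$.
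\begin{enumerate}[(1)]
\item The map $\uMap(X,f)$ is a $(c-2)$-connective realization fibration.
\item If $f$ is an equivalence below weight $q\geq\max(2,\dim X)$, then the square
\[
\begin{tikzcd}
{|\uMap(X,\sY)|} \ar[r] \ar[d] & \Map(X,|\sY|) \ar[d] \\
{|\uMap(X,\sP)|} \ar[r] & \Map(X,|\sP|)
\end{tikzcd}
\]
is Cartesian.
\end{enumerate}
\end{thm}

Theorem \ref{D} is the case $\sP=\ast$ of (2).

\begin{proof}
\textbf{Step 1.} Put $\sP_0=\sP$, and define inductively
\[
E_i=\operatorname{Cofib}(\Sigma^\infty\sY\ra\Sigma^\infty\sP_i),\qquad
\sP_{i+1}=\operatorname{Fib}(\sP_i\ra\Omega^\infty E_i).
\]
The canonical null-homotopy lifts $\sY\ra\sP_i$ to $\sP_{i+1}$. We claim that $\sY\ra\sP_i$ is $(c+i)$-connective and that $E_i$ is $(c+i+1)$-connective.

Suppose the fiber $\sF$ of $\sY\ra\sP_i$ is $m$-connective, with $m\geq2$. Let $E^0$ be the cofiber formed in sheaves of spectra, so that $E_i$ is its motivic localization. Apply the Blakers--Massey and Freudenthal theorems on stalks. They show that $E^0$ is $(m+1)$-connective, that $\pi_m\sF\ra\pi_{m+1}E^0$ is bijective, and that $\pi_{m+1}\sF\ra\pi_{m+2}E^0$ is surjective.

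Since $\pi_m\sF$ is strictly invariant, localization does not change $\pi_{m+1}E^0$. It replaces $\pi_{m+2}E^0$ by its reflection into strictly invariant sheaves. This reflection is right exact and fixes $\pi_{m+1}\sF$, so the surjectivity persists. Therefore the fiber of $\sF\ra\Omega^{\infty}\Sigma^{-1}E_i$ is $(m+1)$-connective. This is the fiber of $\sY\ra\sP_{i+1}$, so the claim follows.

\textbf{Step 2.} By Lemma \ref{lem:elementary}(1), the sheaf $\uMap(X,\Omega^\infty E_i)$ is $(c+i-1)$-connective, and in particular connected. By Lemma \ref{lem:principal}, the map
\[
\uMap(X,\sP_{i+1})\ra\uMap(X,\sP_i)
\]
is a realization fibration. It is also $(c+i-2)$-connective.

The map $\uMap(X,\sY)\ra\uMap(X,\sP_i)$ is $(c+i-2)$-connective as well. Indeed, on the small Nisnevich site of a fixed $U$, the map to $\uMap(X,\sP_j)$ is $(c+j-\dim X-\dim U)$-connective on sections. For large $j$, composing with the finitely many maps from stage $j$ down to stage $i$ gives the assertion.

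The case $i=0$ is the connectivity statement in (1). Base change and realization preserve connectivity of maps. So for any base change of $\uMap(X,f)$, the realized square differs from the Cartesian square for $\sP_i\ra\sP$ by maps whose connectivity tends to infinity with $i$. This proves (1).

\textbf{Step 3.} Under the hypothesis of (2), $E_0$ is $q$-effective. If $E_i$ is $q$-effective, then $\sP_{i+1}\ra\sP_i$ is an equivalence below weight $q$ by Lemma \ref{lem:closure}. Hence so is $\sY\ra\sP_{i+1}$, and $E_{i+1}$ is $q$-effective.

By Lemma \ref{lem:principal}, the comparison maps form a map of fiber sequences
\[
\begin{tikzcd}[column sep=small]
{|\uMap(X,\sP_{i+1})|} \ar[r] \ar[d] & {|\uMap(X,\sP_i)|} \ar[r] \ar[d] & {\Omega^\infty|\uMap(X,E_i)|} \ar[d] \\
\Map(X,|\sP_{i+1}|) \ar[r] & \Map(X,|\sP_i|) \ar[r] & \Omega^\infty\Map(X,|E_i|).
\end{tikzcd}
\]
The right vertical map is an equivalence by Proposition \ref{prop:stable}, so the left square is Cartesian. Thus (2) holds with $\sP_i$ in place of $\sY$.

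The connectivity of $|\uMap(X,\sY)|\ra|\uMap(X,\sP_i)|$ tends to infinity by Step 2. So does that of $\Map(X,|\sY|)\ra\Map(X,|\sP_i|)$, because $X(\C)$ has the homotopy type of a finite complex. This proves (2).
\end{proof}

\section{Bundles and gauge groups on affine surfaces}

The goal of this section is Theorem \ref{B}. We first verify that the comparison theorem applies to $\B G$.

\subsection{Recollection on the classifying space}

Let $\B_\Nis G$ be the stack of Nisnevich-locally trivial $G$-torsors. Inside $\uMap$, and when we speak of homotopy sheaves, $\B G$ denotes its motivic localization. Its realization is the topological classifying space.

\begin{thm}
\label{thm:BG}
\leavevmode
\begin{enumerate}[(i)]
\item \textup{(\cite[\S\S2.3--2.4]{AHW2}, \cite[Theorem 2.4]{AHW3})} For a smooth algebra $R$ one has $H^1_\Nis(R,G)\cong H^1_\Nis(R[t],G)$. On smooth affine schemes, $\B G$ and $\Omega\B G$ are obtained by applying the singular construction to $\B_\Nis G$ and to $G$.
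\item \textup{(\cite{MS})} The space $\B G$ is simply connected. The sheaf $\pi_2\B G$ is $K_2^{MW}$ if $G$ is symplectic (including $\SL_2$), and $K_2^M$ otherwise. A long root subgroup $\SL_2\subset G$ induces a surjection on these sheaves.
\end{enumerate}
\end{thm}

For $X$ smooth and affine, (i) shows that the maps
\begin{equation}
\label{eq:AHW}
\uMap(X,\B_\Nis G)\ra\uMap(X,\B G)
\qquad\text{and}\qquad
G[X]\ra\Omega\,\uMap(X,\B G)
\end{equation}
are motivic equivalences. In particular, the base point component of $\uMap(X,\B G)$ has realization $\B|G[X]|$.

\begin{prop}
\label{prop:effective}
The spaces $G$ and $\B G$ are $2$-effective.
\end{prop}

\begin{proof}
By the bar construction it is enough to treat $G$. We write $\equiv$ for equivalence of suspension spectra modulo $\SHS(2)$. Note that $\Gm\wedge\Gm\equiv0$ and $\SL_2\simeq S^1\wedge\Gm^{\wedge2}\equiv0$.

Choose opposite Borel subgroups with maximal torus $T$, and let $V\subset G$ be the union of the Bruhat cells of codimension at most one. By purity, $G/V$ is built from Thom spaces of bundles of rank at least two. Hence $V\equiv G$.

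Let $V_0$ be the open cell, and let $V_i$ be its union with the cell of the $i$-th simple reflection. The $V_i$ cover $V$ and meet pairwise in $V_0$, so $V/V_0\simeq\bigvee_iV_i/V_0$. Up to affine spaces, $V_0\subset V_i$ is the inclusion of $T$ into the $i$-th Levi subgroup $L_i$ of semisimple rank one.

Since $G$ is simply connected, $T$ is the product of the images of the simple coroots. As a map of varieties, $T\ra L_i$ is thus the product of $\Gm\ra\SL_2$ with the identity of the remaining factors. Therefore $L_i/T\equiv\Sigma\Gm$, and the boundary map $L_i/T\ra\Sigma T$ is the suspension of the $i$-th simple coroot. These coroots also give $\bigvee_i\Gm\equiv T$. So the boundary map $V/V_0\ra\Sigma V_0$ is an equivalence modulo $\SHS(2)$, and $V\equiv0$.
\end{proof}

\subsection{The stack of bundles}

For the rest of this section $X$ is a smooth connected affine surface. The stack $\Bun_G(X)$ sends $U$ to the groupoid of all $G$-torsors on $U\times X$.

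\begin{thm}
\label{thm:bun}
The comparison map $|\Bun_G(X)|\ra\Map(X,\B G)$ is an equivalence.
\end{thm}

\begin{proof}
By Theorem \ref{thm:comparison}, Proposition \ref{prop:effective} and \eqref{eq:AHW}, the statement holds for the substack $\uMap(X,\B_\Nis G)$. We check the hypothesis of Lemma \ref{lem:alteration} for its inclusion.

Take a torsor on $U\times X$ with $U$ connected. Every $G$-torsor over the function field of a surface over an algebraically closed field is trivial, by Serre's Conjecture II for such fields \cite{dJHS}. So our torsor becomes generically trivial after a finite extension of $\C(U)$. Let $U'$ be a resolution of the normalization of $U$ in this extension. A generically trivial $G$-torsor on the smooth variety $U'\times X$ is Zariski-locally trivial \cite{CTO}, as required.
\end{proof}

\subsection{Computation: the homotopy type of the gauge group}

\begin{thm}
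\label{thm:gauge}
There is a fiber sequence $\B|G[X]|\ra\Map(X,\B G)\ra|\sC_X|$.
\end{thm}

\begin{proof}
Put $A=\pi_2\B G$. The spectrum $\uMap(X,\Sigma^2A)$ is connective, and we let $\sH$ be its $\pi_0$. Consider
\[
\uMap(X,\B G)\ra\uMap(X,K(A,2))\ra\sH .
\]
Both maps are $1$-connective realization fibrations. For the first, apply Theorem \ref{thm:comparison}(1) with $c=3$. For the second, apply Lemma \ref{lem:principal} to the Postnikov invariant of the spectrum. So the fiber of the composite is the base point component, and this fiber sequence is preserved by realization. With Theorem \ref{thm:bun} we obtain a fiber sequence
\[
\B|G[X]|\ra\Map(X,\B G)\ra|\sH|.
\]

If $A=K_2^M$, then $\sH=\sC_X$ by Bloch's formula. If $A=K_2^{MW}$, the surjection $A\ra K_2^M$ has kernel the sheaf $I^3$. This sheaf vanishes on surfaces over algebraically closed fields, since their function fields are $C_2$. Hence $\sH\ra\sC_X$ is bijective on algebraically closed fields. Applying Lemma \ref{lem:elementary}(2) to its kernel and cokernel gives $|\sH|\simeq|\sC_X|$.
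\end{proof}

\begin{cor}
\label{cor:pg}
Let $\bar X$ be a smooth compactification of $X$. The map $|G[X]|\ra\Map(X,G)$ is an equivalence if $\CH_0(X)=0$. If it is an equivalence, then $H^2(\bar X,\mathcal{O})=0$.
\end{cor}

\begin{proof}
Suppose $\CH_0(X)=0$. A zero-cycle over any algebraically closed extension of $\C$ is defined over a countable algebraically closed subfield. This subfield embeds in $\C$ over a field of definition of $X$. Chow groups inject under extensions of algebraically closed fields, so the cycle is rationally trivial. Thus $|\sC_X|\simeq\ast$ by Lemma \ref{lem:elementary}(2), and Theorem \ref{thm:gauge} gives the first claim.

For the second, let $x\in H^3(G,\Q)$ be a generator. It has Hodge type $(2,2)$. A loop $\gamma$ in $\Map(X,G)$ defines a class $\gamma^*x/[S^1]\in H^2(X,\Q)$. These classes span $H^2(X,\Q)$, because $X$ has the homotopy type of a $2$-complex and $G$ is $2$-connected.

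By assumption we may take $\gamma$ to lie in a closed subscheme $Z\subset G[X]$ of finite type. The pullback of $x$ along $Z\times X\ra G$ has a K\"unneth component in
\[
\mathrm{Fil}^2\big(H^1(Z)\otimes H^2(X)\big).
\]
Since $\mathrm{Fil}^2H^1(Z)=0$ by \cite[8.2.4]{Del}, this component lies in $H^1(Z)\otimes\mathrm{Fil}^1H^2(X)$. So $\gamma^*x/[S^1]\in\mathrm{Fil}^1H^2(X)$. We conclude that $H^2(\bar X,\mathcal{O})=H^2(X,\C)/\mathrm{Fil}^1$ vanishes.
\end{proof}

\begin{rem}
Bloch's conjecture states that $p_g(\bar X)=0$ implies $\CH_0(\bar X)_{\deg0}\cong\mathrm{Alb}(\bar X)$. This forces $\CH_0(X)=0$. Indeed, $H^1_c(X,\Q)=0$, so for weight reasons $H^1(\bar X,\Q)$ injects into the cohomology of the normalized boundary. The Jacobians of the boundary curves therefore generate $\mathrm{Alb}(\bar X)$.
\end{rem}

\section{Higher loop groups}

We replace Laurent series by Laurent polynomials, compute the resulting homotopy types, and then deduce the classification of extensions.

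\subsection{Laurent series and Laurent polynomials}

\begin{prop}
\label{prop:formal}
The inclusion $G[\Gm^n]\ra L^nG$ is a motivic equivalence.
\end{prop}

\begin{proof}
We complete one variable at a time. Fix $m$ and put $t=t_m$. For a smooth algebra $R$, set $A=R((t_1))\cdots((t_{m-1}))$ and $\Lambda=\C[t_{m+1}^{\pm1},\dots,t_n^{\pm1}]$, and let
\[
S=A[t]\otimes\Lambda,\qquad \hat S=A[[t]]\otimes\Lambda .
\]
It is enough to show that $G(S[1/t])\ra G(\hat S[1/t])$ is a motivic equivalence of functors of $R$.

The map $S\ra\hat S$ is flat and is an isomorphism modulo $t$. By formal gluing \cite[Tag 05ES]{Stacks}, an element $g\in G(\hat S[1/t])$ defines a torsor over $S$ that is trivial over $\hat S$ and over $S[1/t]$. This torsor has a point over every residue field, so it is Nisnevich-locally trivial.

The ring $A\otimes\Lambda$ is regular, hence a filtered colimit of smooth algebras by Popescu's theorem. By Theorem \ref{thm:BG}(i), the torsor is pulled back from $t=0$, where it is trivial. Thus $g\in G(\hat S)\cdot G(S[1/t])$. The two subgroups meet in $G(S)$, so
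\[
G(\hat S[1/t])=G(\hat S)\times^{G(S)}G(S[1/t]).
\]

The action is free, so the right side is the colimit of a two-sided bar construction. The substitution $t\mapsto ut$, with $u$ the coordinate of $R[u]$, retracts both $G(S)$ and $G(\hat S)$ onto $G(A\otimes\Lambda)$. Hence $G(S)\ra G(\hat S)$ is a motivic equivalence. Motivic localization preserves colimits and finite products, and the claim follows.
\end{proof}

By Morel's theorem on $\Omega_{\Gm}$, the space $\uMap(\Gm^n,\B G)$ is simply connected, with homotopy sheaves $\bigoplus_J(\pi_i\B G)_{-|J|}$. Together with \eqref{eq:AHW} and Proposition \ref{prop:formal}, this gives a motivic equivalence
\begin{equation}
\label{eq:model}
\B L^nG\simeq\uMap(\Gm^n,\B G).
\end{equation}
Under it, $\rho_n$ is obtained by looping the comparison map.

\subsection{Integral homotopy types}

\begin{thm}
\label{thm:double}
The map $\rho_n$ is an equivalence for $n\leq2$.
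\end{thm}

\begin{proof}
By Proposition \ref{prop:effective}, Theorem \ref{thm:comparison}(2) applies to $\B G\ra\ast$ with $X=\Gm^n$ and $q=2$. By \eqref{eq:model} it gives $\B|L^nG|\simeq\Map(\T^n,\B G)$. Now take loop spaces.
\end{proof}

\begin{thm}
\label{thm:SL}
Let $r\geq\max(2,n-1)$. Then $\rho_n$ for $\SL_r$ is the product, over $J\subset\{1,\dots,n\}$, of the covers $\tau_{\geq|J|-2}\Omega^{|J|}\SU(r)\ra\Omega^{|J|}\SU(r)$. In particular, it is injective on all homotopy groups and bijective in degrees $\geq n-2$.
\end{thm}

\begin{proof}
For a group $H$ in motivic spaces, multiplication gives $\uMap(\Gm^n,H)\simeq\prod_J\Omega_{\Gm}^{|J|}H$. This is natural in $H$ and compatible with the corresponding splitting of $\Map(\T^n,|H|)$. So we must identify $|\Omega^j_{\Gm}\SL_r|\ra\Omega^j\SU(r)$ for $j\leq r+1$. For $j\leq2$ this is Theorem \ref{thm:double}, so let $j\geq3$.

The map $\B\SL_m\ra\B\SL_{m+1}$ is the complement of the zero section in the universal bundle. Its fiber is $\A^{m+1}\setminus0$, and its cofiber is a Thom space of rank $m+1$. Hence $\B\SL_r\ra\B\SL$ is $2$-connective and is an equivalence below weight $r+1$. Apply Theorem \ref{thm:comparison}(2) with $X=\Gm^j$, take loops, and pass to the last factor. We obtain a Cartesian square
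\[
\begin{tikzcd}
{|\Omega^j_{\Gm}\SL_r|} \ar[r] \ar[d] & \Omega^j\SU(r) \ar[d] \\
{|\Omega^j_{\Gm}\SL|} \ar[r] & \Omega^j\SU .
\end{tikzcd}
\]

The space $\B\SL$ is the $2$-connective cover of $\Omega^\infty\omega^\infty\KGL=\Z\times\B\mathrm{GL}$. Double contraction kills the sheaves $\Z$ and $\Gm$. So Bott periodicity gives
\[
\Omega^j_{\Gm}\B\SL\simeq\Omega^\infty\Sigma^j\omega^\infty\KGL .
\]
The counit $|\omega^\infty\KGL|\ra|\KGL|$ is the map $ku\ra KU$. By naturality of the counit, the comparison map for $\Omega^j_{\Gm}\B\SL$ is therefore the $j$-connective cover of $\Omega^j\B\SU$. Hence the bottom arrow of the square is the $(j-1)$-connective cover. Since $\pi_{2j-2}\SU=0$, it is also the $(j-2)$-connective cover.

Finally, $\SU(r)\ra\SU$ is bijective on homotopy groups in degrees $\leq2r-1$, and $2j-3\leq2r-1$. So the right arrow is an equivalence after applying $\tau_{\leq j-3}$. The top arrow is thus the $(j-2)$-connective cover.
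\end{proof}

\begin{thm}
\label{thm:three}
For every $G$, the map $\rho_3$ is an equivalence onto the identity component.
\end{thm}

\begin{proof}
Let $\SL_2\subset G$ be a long root subgroup, and let $E$ be the cofiber of $\Sigma^\infty\SL_2\ra\Sigma^\infty G$. It is $2$-effective by Proposition \ref{prop:effective}. By the Bruhat decomposition, $M(E)$ is a finite extension of Tate motives. It is therefore $3$-effective as soon as it has no nonzero maps to shifts of $\Z(2)$.

The map $\Z(2)[2]\ra K_2^M$ becomes an equivalence after double contraction, so we may test with $K_2^M$ instead. By \cite[\S4]{BD}, the groups $H^i(G,K_2^M)$ are $K_2(\C)$ for $i=0$, $\Z$ for $i=1$, and zero otherwise, and restriction to $\SL_2$ is an isomorphism. So $M(E)$ is $3$-effective, and by Lemma \ref{lem:conservative}(2) so is $E$.

It follows that $\B\SL_2\ra\B G$ is an equivalence below weight $3$. It is $2$-connective by Theorem \ref{thm:BG}(ii). By Theorem \ref{thm:comparison}(2), the map $|\B L^3G|\ra\Map(\T^3,\B G)$ has the same fiber as the corresponding map for $\SL_2$. That fiber is discrete by Theorem \ref{thm:SL}. Since $|\B L^3G|$ is simply connected, our map is the universal cover.
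\end{proof}

\subsection{Computation: the rational motive}

We write $K(\Q(a),p)=\Omega^\infty\omega^\infty\Q(a)[p]$. For $0\leq a<p$ this space is $(p-a)$-connective, and it has realization $K(\Q,p)$ by Proposition \ref{prop:counit}.

\begin{lem}
\label{lem:EM}
A finite product of spaces $K(\Q(a),p)$ with $0\leq a<p$ has rational motive $\Sym\big(\bigoplus\Q(a)[p]\big)$. Its rational motivic cohomology is free graded commutative on the fundamental classes, over that of $\C$.
\end{lem}

\begin{proof}
Write the product as $\Omega^\infty E$, with $E$ a connected complex of sheaves of $\Q$-vector spaces. The diagonal maps induce $\Q[\Omega^\infty E]\ra\prod_m\Sym^mE=\bigoplus_m\Sym^mE$. This is an equivalence on stalks, by the classical computation of the rational homology of an infinite loop space. The rational motive of $E$ is $\bigoplus\Q(a)[p]$, because effective rational \'etale motives with and without transfers agree \cite[Appendix B]{Ayo}.
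\end{proof}

\begin{thm}
\label{thm:rational}
For all $n$, the classes $P_{i,J}$ induce an equivalence
\[
M(\B L^nG)_\Q\simeq\Sym\Big(\bigoplus_{i}\ \bigoplus_{|J|\leq d_i}\Q(d_i-|J|)[2d_i-|J|]\Big)
\]
and a rational homotopy equivalence
\[
|\B L^nG|\ra\prod_i\prod_{|J|\leq d_i}K(\Q,2d_i-|J|).
\]
The classes $P_{i,J}$ with $|J|>d_i$ vanish on $|\B L^nG|$.
\end{thm}

\begin{proof}
The rational motive of $\B G$ is a summand of that of $\B T$, so it is a sum of motives $\Q(a)[2a]$. Its Chow ring is $\Q[P_1,\dots,P_\ell]$ by \cite{EG}. By Lemma \ref{lem:EM}, the map
\[
P:\B G\ra\sK=\prod_iK(\Q(d_i),2d_i)
\]
is an equivalence on rational motives. Both spaces are simply connected and $2$-effective, by Proposition \ref{prop:effective} and Lemma \ref{lem:closure}. By Lemma \ref{lem:conservative}(1), $\Sigma^\infty P$ is a rational equivalence.

Rationalization on stalks keeps homotopy sheaves strictly invariant and commutes with $\Sigma^\infty$. Moreover, $\Sigma^\infty$ is conservative on simply connected motivic spaces \cite[Corollary 2.23]{WW}. So $P$ is an isomorphism on rational homotopy sheaves. By exactness of contraction, the same holds for
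\[
\uMap(\Gm^n,\B G)\ra\uMap(\Gm^n,\sK)\simeq\prod_i\prod_{|J|\leq d_i}K\big(\Q(d_i-|J|),2d_i-|J|\big).
\]
The last equivalence uses $\Omega_{\Gm}\Q(a)=\Q(a-1)[-1]$ for $a\geq1$ and $\Omega_{\Gm}\Q(0)=0$. It is given by the K\"unneth components, which realize to the $P_{i,J}$. The components with $|J|>d_i$ are zero.

On stalks the displayed map is a rational equivalence of simply connected spaces, and hence a rational homology equivalence. It therefore induces equivalences on rational motives and on the rational homology of realizations. Now use \eqref{eq:model} and Lemma \ref{lem:EM}.
\end{proof}

The rational homotopy of $\Map(\T^n,\B G)$ in positive degrees has one generator for each pair $(i,J)$ with $2d_i>|J|$. So for every $G$ the map $\rho_n$ is rationally injective on homotopy groups, and rationally bijective in degrees $\geq n-2$. It is not an equivalence for any $n\geq3$, since it misses the pairs $(1,J)$ with $|J|=3$.

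\subsection{Application: central extensions of iterated loop groups}

A central extension of $L^nG$ by $\B^{n-1}\Gm$ is a map of group stacks $L^nG\ra\B^n\Gm$. We work on $\Sm$ and take deloopings of $\Gm$ in the \'etale topology. The isomorphism classes then form the group
\[
\mathrm{Ext}_n(G)=H^{n+1}_\et(\B L^nG,\Gm).
\]
The exponential sequence gives a map $\beta:\mathrm{Ext}_n(G)\ra H^{n+2}(|\B L^nG|,\Z)$. By Theorem \ref{thm:rational}, the weights of the $P_{i,J}$ define a grading on $H^*(|\B L^nG|,\Q)$.

\begin{thm}
\label{thm:extensions}
The kernel of $\beta$ is divisible, and its image consists of the classes whose rationalization has weight one. For $n=2$ the map $\beta$ is injective, and its image consists of the classes that are rationally of the form $P/[\T^2]$ with $P\in H^6(\B G,\Q)$.
\end{thm}

\begin{proof}
For $U\in\Sm$, the map $R\Gamma_\et(U,\Gm)[-1]\ra R\Gamma(U(\C),\Z)$ is an equivalence modulo every positive integer, by the Kummer sequence and Artin's comparison theorem. It therefore forms a Cartesian square with its rationalization:
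\[
\begin{tikzcd}
R\Gamma_\et(U,\Gm)[-1] \ar[r] \ar[d] & R\Gamma(U(\C),\Z) \ar[d] \\
R\Gamma(U,\Q(1)) \ar[r] & R\Gamma(U(\C),\Q).
\end{tikzcd}
\]
Taking limits, the same square is Cartesian for $\sB=\B L^nG$ in place of $U$.

Let $H^m_w$ be the weight $w$ part of $H^m(|\sB|,\Q)$. By Theorem \ref{thm:rational},
\[
H^m(\sB,\Q(1))\cong H^m_1\oplus\big(H^{m-1}_0\otimes\C^\times\big).
\]
The bottom arrow includes the first summand and kills the second. The Mayer--Vietoris sequence now gives the image of $\beta$. It also gives an exact sequence
\[
0\ra \frac{H^{n+1}(|\sB|,\Q)}{H^{n+1}_1+\operatorname{im}H^{n+1}(|\sB|,\Z)}\ra\ker\beta\ra H^{n+1}_0\otimes\C^\times\ra0,
\]
so $\ker\beta$ is divisible.

For $n=2$, the group $H^3(|\sB|,\Q)$ is spanned by $P_{1,\{1\}}$ and $P_{1,\{2\}}$, which have weight one. Hence $\ker\beta=0$. The group $H^4(|\sB|,\Q)$ is spanned by $P_1$ in weight two, by $P_{1,\{1,2\}}^2$ in weight zero, and by the $P_{i,\{1,2\}}$ with $d_i=3$ in weight one. This gives the last assertion.
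\end{proof}

With Theorem \ref{thm:double} this proves Theorem \ref{E}. A simple group has an invariant of degree three exactly when it is $\SL_r$ with $r\geq3$, which gives the ranks stated in the introduction.

\begin{rem}
\label{rem:det}
We locate the determinant in this classification. For a representation $V$ and smooth $R$, it is the composite
\[
\B L^nG(R)\ra K\big(R((t_1))\cdots((t_n))\big)\ra\B^nK(R)\ra\B^n\mathrm{Pic}^{\rm gr}(R).
\]
The middle arrow is the iterated index map, which agrees up to sign with the iterated boundary map of the localization sequence \cite{BGW}. On Laurent polynomials this boundary is the projection in the fundamental theorem of K-theory. Under the Chern character it becomes the last K\"unneth component. Rationally, $K\ra\mathrm{Pic}^{\rm gr}$ is the projection onto weights zero and one. So, up to signs, the rational class of the determinant is
\[
\big(\mathrm{ch}_n(V)/[\T^n],\ \mathrm{ch}_{n+1}(V)/[\T^n]\big),
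\]
where the first entry is the grading. For the standard representation of $\SL_r$ with $r\geq3$ and $n=2$, the second entry spans $\mathrm{Ext}_2(\SL_r)\otimes\Q$.
\end{rem}

\begin{rem}
For $n=3$ there are extensions that are not transgressed from invariant polynomials. The nine products $P_{1,\{a\}}P_{1,\{b,c\}}$ are linearly independent and have degree five and weight one. The transgressions of quartic invariants meet their span only in the line through $P_1^2/[\T^3]$.
\end{rem}

\end{document}
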